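\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{slanted}{\medskipamount}{\medskipamount}{\slshape}{}
  {\bfseries}{.}{.5em}{{\mdseries\thmnumber{(#2) }}\thmname{#1}}
\newtheoremstyle{upright}{\medskipamount}{\medskipamount}{\upshape}{}
  {\bfseries}{.}{.5em}{{\mdseries\thmnumber{(#2) }}\thmname{#1}}
\theoremstyle{slanted}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{upright}
\newtheorem{stp}[thm]{Setup}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\DeclareMathOperator{\Hom}{Hom}
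\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\HH}{H}

\title[Exponential growth of Bass numbers]{Exponential growth of Bass
  numbers and of resolutions of semidualizing complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that the Betti numbers of a semidualizing complex over a
  commutative noetherian local ring grow exponentially, unless the
  complex is a shift of the ring. It follows that the Bass numbers of
  every non-Gorenstein local ring grow exponentially. This answers
  questions of Huneke, of Jorgensen and Leuschke, and of Christensen,
  Striuli, and Veliche.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\noindent
Let $(R,\m,k)$ be a commutative noetherian local ring. The
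semidualizing modules of Foxby \cite{Foxby} and Golod \cite{Golod}, and
the semidualizing complexes of Christensen \cite{Christensen}, include
both the ring itself and its dualizing complexes. Each such object $C$
has an \textsl{Auslander class} $\A_C$ and a \textsl{Bass class} $\B_C$,
see Avramov--Foxby \cite{AF} and \cite{Christensen}.

\medskip
\noindent
Enochs--Holm \cite{EH} proved that, when $C$ is a module, these classes
are large enough to approximate all $R$--modules. Much less is known
about the size of the minimal resolutions of their objects, or even of
$C$ itself.

\medskip
\noindent
For a dualizing complex this is an old problem, because its Betti
numbers are, up to a shift, the \textsl{Bass numbers}
$\mu^n(R)=\rank_k\Ext^n_R(k,R)$. By Bass \cite{Bass}, they vanish for
$n\gg0$ exactly when $R$ is Gorenstein. Huneke asked if a Cohen--Macaulay
ring whose Bass numbers are merely \textsl{bounded} has to be Gorenstein,
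see \cite{JL,SW}. Jorgensen--Leuschke \cite{JL} asked if the Bass numbers
of a non-Gorenstein Cohen--Macaulay ring always grow
\textsl{exponentially}, and Christensen--Striuli--Veliche \cite{CSV}
raised this question for all local rings.

\medskip
\noindent
Exponential growth has been established for several families of rings.
Among them are Golod rings, nontrivial fiber products, Teter rings, and
rings with $\m^3=0$, see \cite{JL,CSV}, and rings of embedding codepth at
most three, see Avramov \cite{Avramov}. Sather-Wagstaff \cite{SW}
obtained polynomial lower bounds from chains of semidualizing complexes.
As far as we know, even Huneke's question has remained open for artinian
rings.

\medskip
\noindent
We answer all three questions, with no restriction on the local ring
$R$. The following are Theorems \eqref{thm:A} and \eqref{thm:B}.

\begin{thmA}
  Let $C$ be a semidualizing $R$--complex which is not isomorphic to a
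  shift of $R$. There are real numbers $\varepsilon>0$ and $\alpha>1$
  such that
  \[
    \beta_n(C)\geqslant\varepsilon\sum_{i<n}\beta_i(C)
    \quad\text{and}\quad
    \beta_n(C)\geqslant\alpha^n
    \qquad\text{for all } n\gg0.
  \]
\end{thmA}

\begin{thmB}
  If $R$ is not Gorenstein, then there are real numbers $\varepsilon>0$
  and $\alpha>1$ such that
  \[
    \mu^n(R)\geqslant\varepsilon\sum_{i<n}\mu^i(R)
    \quad\text{and}\quad
    \mu^n(R)\geqslant\alpha^n
    \qquad\text{for all } n\gg0.
  \]
\end{thmB}

\noindent
The growth of $C$ is inherited by the injective resolutions of nonzero
finitely generated modules in $\A_C$, and by the free resolutions of
those in $\B_C$. In the dualizing case this gives Corollary
\eqref{cor:Gdim}:

\begin{corC}
  Assume that $R$ has a dualizing complex and is not Gorenstein, and let
  $M\neq0$ be a finitely generated $R$--module.
  \begin{enumerate}
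  \item[\upshape(a)] If $M$ has finite Gorenstein projective dimension,
    then its Bass numbers grow exponentially.
  \item[\upshape(b)] If $M$ has finite Gorenstein injective dimension,
    then its Betti numbers grow exponentially.
  \end{enumerate}
\end{corC}

\noindent
Here is the idea, for $R$ artinian. If the resolution of $C$ grows
slowly, then it has truncations $L$ whose homology is negligible compared
to their rank. From $L\otimes_R\Hom_R(L,R)$ one gets a doubly infinite
minimal complex of free modules which is almost exact, and which stays so
under $C\otimes_R-$. Its cokernels behave like modules in $\A_C$; compare
\cite[prop.\,(3.6)]{EH}. This allows us to repeat the construction
relative to such a cokernel, using a much shorter truncation. After $j$
rounds we have an almost exact complex with one differential whose
entries lie in $\m^j$, and for large $j$ that is absurd.

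\medskip
\noindent
Two ingredients have precedents. Neglecting the ends of long truncations
is F{\o}lner's device from the theory of amenable groups, used
homologically by Cheeger--Gromov \cite{CG}. The final contradiction is an
asymptotic form of Gerko's result \cite{Gerko} that the Loewy length of
an artinian ring bounds the size of a Tor-independent family of non-free
modules.

\section{Preliminaries}

\noindent
This section fixes the notation and proves two elementary lemmas.

\begin{stp}
  From now on $(R,\m,k)$ is a commutative noetherian local ring, and $K$
  is the Koszul complex on a finite set of generators of $\m$. All
  functors $\otimes$ and $\Hom$ are taken over $R$. Complexes are indexed
  homologically, $\Sigma$ is the shift, and $\simeq$ denotes isomorphism
  in the derived category $\mathsf{D}(R)$.

  \medskip
  \noindent
  A complex $X$ is \emph{bounded below} if $X_i=0$ for $i\ll0$, and
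  \emph{bounded above} if $X_i=0$ for $i\gg0$. It is \emph{finite} if
  $\bigoplus_i\HH_i(X)$ is finitely generated. By a \emph{free complex}
  we mean a possibly unbounded complex $P$ of finitely generated free
  modules. It is \emph{minimal} if $\partial(P)\subseteq\m P$, and we
  write $P^*=\Hom(P,R)$.
\end{stp}

\begin{dfn}
  The \emph{Betti numbers} and the \emph{Bass numbers} of a finite
  complex $M$ are
  \[
    \beta_n(M)=\rank_k\Tor^R_n(k,M)
    \quad\text{and}\quad
    \mu^n(M)=\rank_k\Ext_R^n(k,M).
  \]
  A sequence $(a_n)$ \emph{grows exponentially} if there is a real number
  $\alpha>1$ with $a_n\geqslant\alpha^n$ for all $n\gg0$.
\end{dfn}

\noindent
A finite complex $M$ has a minimal free resolution, that is, a bounded
below minimal free complex $F\simeq M$, and one has
$\rank F_n=\beta_n(M)$. If $\HH(M)\neq0$, then $M$ has a nonzero Betti
number and a nonzero Bass number.

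\medskip
\noindent
The next two definitions are \cite[def.\,(2.1) and (4.1)]{Christensen}.

\begin{dfn}
  A finite complex $C$ is \emph{semidualizing} if the homothety morphism
  $R\to\RHom(C,C)$ is an isomorphism in $\mathsf{D}(R)$. It is
  \emph{dualizing} if it also has finite injective dimension.
\end{dfn}

\begin{dfn}
  Let $C$ be semidualizing, and let $M$ be a complex with bounded
  homology.
  \begin{enumerate}
  \item $M$ is in the \emph{Auslander class} $\A_C$ if $C\Lotimes M$ has
    bounded homology and the natural morphism $M\to\RHom(C,C\Lotimes M)$
    is an isomorphism.
  \item $M$ is in the \emph{Bass class} $\B_C$ if $\RHom(C,M)$ has
    bounded homology and the natural morphism $C\Lotimes\RHom(C,M)\to M$
    is an isomorphism.
  \end{enumerate}
\end{dfn}

\noindent
The following standard fact lets us count lengths over rings of any
dimension.

\begin{lem} \label{lem:model}
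  If $\bigoplus_i\HH_i(M)$ has finite length, then $M\simeq V$ for a
  bounded complex $V$ of modules of finite length.
\end{lem}

\begin{proof}
  The minimal injective resolution of $M$ consists of $\m$--power torsion
  modules. A soft truncation of it is a bounded complex $I\simeq M$ of
  such modules. We choose finitely generated submodules
  $V_i\subseteq I_i$ by ascending induction on $i$. Let $V_i$ be
  generated by finitely many cycles whose classes generate $\HH_i(I)$,
  together with preimages of finitely many generators of
  $V_{i-1}\cap\partial(I_i)$. Then
  $\partial(V_i)=V_{i-1}\cap\partial(I_i)$. Hence $V$ is a subcomplex,
  and $\HH(V)\to\HH(I)$ is bijective. Each $V_i$ is finitely generated
  and $\m$--power torsion, so it has finite length.
\end{proof}

\noindent
The next bound also follows from the uniform Artin--Rees theorem of
Aberbach--Hosry--Striuli \cite{AHS}. We give a direct proof.

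\begin{lem} \label{lem:ratio}
  There is an integer $\lambda\geqslant1$ such that every finite complex
  $M$ satisfies $\beta_{n+1}(M)\leqslant\lambda\beta_n(M)$ for $n\gg0$.
\end{lem}

\begin{proof}
  Take $V\simeq K$ as in Lemma \eqref{lem:model}, and $j\geqslant1$ with
  $\m^jV=0$. A cycle whose class generates $\HH_0(V)\cong k$ defines a
  morphism $R/\m^j\to V$. The composite
  \[
    R/\m^j\longrightarrow V\simeq K\longrightarrow k
  \]
  in $\mathsf{D}(R)$ is given by a surjective homomorphism of modules
  $\pi$, with kernel $\m/\m^j$. The map $\Tor_{n+1}^R(M,\pi)$ factors
  through $\HH_{n+1}(M\otimes K)$, which is zero for $n\gg0$. For such
  $n$ the connecting map
  \[
    \Tor^R_{n+1}(M,k)\longrightarrow\Tor^R_n(M,\m/\m^j)
  \]
  is injective. Its target is a subquotient of $(\m/\m^j)^{\beta_n(M)}$,
  so we can let $\lambda$ be the length of $R/\m^j$.
\end{proof}

\section{Asymptotically exact complexes}

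\noindent
Our goal here is Proposition \eqref{prp:main}. It gives a condition under
which the two ends of every truncation of a free complex carry a fixed
proportion of the total rank. Theorems A and B will follow quickly from
it.

\begin{dfn} \label{dfn:defect}
  Write $\ell$ for length. For a complex $X$ of modules of finite length
  put
  \[
    h_i(X)=\ell(\HH_i(X)),\qquad h(X)=\sum_ih_i(X),\qquad
    \ell(X)=\sum_i\ell(X_i).
  \]
  The \emph{defects} of a morphism $p$ between such complexes are the
  numbers
  \[
    d_i(p)=h_i(\Cone p).
  \]
\end{dfn}

\begin{lem} \label{lem:defect}
  If $p$ and $q$ are composable morphisms between complexes of modules of
  finite length, then
  \[
    d_i(qp)\leqslant d_i(p)+d_i(q)
    \quad\text{and}\quad
    d_i(q)\leqslant d_i(qp)+d_{i-1}(p).
  \]
\end{lem}

\begin{proof}
  The octahedral axiom yields an exact sequence
  \[
    \HH_i(\Cone p)\to\HH_i(\Cone qp)\to\HH_i(\Cone q)\to
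    \HH_{i-1}(\Cone p). \qedhere
  \]
\end{proof}

\begin{lem} \label{lem:tensor}
  Let $P$ be a free complex, and let $Z$ and $Z'$ be complexes of modules
  of finite length. Assume that all three are bounded below, or that all
  three are bounded above.
  \begin{enumerate}
  \item[\upshape(a)] One has
    $h_i(P\otimes Z)\leqslant\sum_a(\rank P_a)\,h_{i-a}(Z)$ for every $i$.
  \item[\upshape(b)] If $Z\simeq Z'$, then $P\otimes Z\simeq P\otimes Z'$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (a) Only finitely many of the modules $P_a$ contribute to $P\otimes Z$
  in degrees $i-1$, $i$, and $i+1$. After a hard truncation we may
  therefore assume that $P$ is bounded. Then $P$ has a finite, degreewise
  split filtration with factors $\Sigma^aP_a$, and the long exact
  homology sequences give the inequality.

  \medskip
  \noindent
  (b) If $P$ is bounded below, then $P\otimes-$ preserves
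  quasi-isomorphisms. In the other case $P^*$ is bounded below, so
  $\Hom(P^*,-)$ preserves quasi-isomorphisms. Moreover
  $P\otimes Z\cong\Hom(P^*,Z)$, because the products that define the
  right-hand side are finite in each degree. The same holds for $Z'$.
\end{proof}

\noindent
We shall need to multiply doubly infinite free complexes. To keep the
ranks finite, we cut each of them into two halves and tensor the halves
separately. The following definition records the result of such a cut;
the doubly infinite complex is $\Cone\theta$.

\begin{dfn}
  Let $j\geqslant0$ and $r\geqslant1$ be integers. A \emph{splice of
  order $j$ and rank $r$} is a morphism $\theta\colon G^+\to G^-$ of free
  complexes such that:
  \begin{itemize}
  \item[(S1)] The modules $G^+_i$ and $G^-_{-i}$ are zero for $i<0$, and
    have rank at most $r(i+1)^j$ for $i\geqslant0$;
  \item[(S2)] $\rank_k(k\otimes\HH_0(G^+))=r$;
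  \item[(S3)] $\theta(G^+)\subseteq\m^jG^-$.
  \end{itemize}
\end{dfn}

\noindent
A splice of high order is far from being a quasi-isomorphism:

\begin{lem} \label{lem:obstruction}
  Let $V$ be a bounded complex of modules of finite length with
  $\HH(V)\neq0$, and let $a$ be the least integer with $\HH_a(V)\neq0$.
  If $\m^jV=0$, then every splice $\theta$ of order $j$ and rank $r$
  satisfies $d_{a+1}(\theta\otimes V)\geqslant r$.
\end{lem}

\begin{proof}
  By (S3) one has $\theta\otimes V=0$. Thus $\Sigma(G^+\otimes V)$ is a
  direct summand of $\Cone(\theta\otimes V)$. The module
  $\HH_a(G^+\otimes V)\cong\HH_0(G^+)\otimes\HH_a(V)$ maps onto
  $\HH_0(G^+)\otimes k$, which has length $r$ by (S2).
\end{proof}

\noindent
The order of a splice can be raised as follows.

\begin{lem} \label{lem:periodic}
  Let $E\neq0$ be a bounded minimal free complex, and put
  $t=\sum_i\rank E_i$. There is a morphism $\sigma\colon T^+\to T^-$ from
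  a bounded below free complex to a bounded above free complex with the
  following properties.
  \begin{enumerate}
  \item[\upshape(a)] If $\theta$ is a splice of order $j$ and rank $r$,
    then $\sigma\otimes\theta$ is a splice of order $j+1$ and rank $tr$.
  \item[\upshape(b)] If $X$ is a bounded complex of modules of finite
    length, then $d_i(\sigma\otimes X)=h(E\otimes X)$ for every $i$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The complex $T=\bigoplus_{a\in\mathbb{Z}}\Sigma^aE$ is a minimal free
  complex with $\rank T_i=t$ for every $i$. Put
  \[
    T^+=(\cdots\to T_1\to T_0\to0)
    \quad\text{and}\quad
    T^-=(0\to T_{-1}\to T_{-2}\to\cdots),
  \]
  where $T_0$ and $T_{-1}$ are both placed in degree $0$. Let $\sigma$ be
  the morphism given in degree $0$ by the differential $T_0\to T_{-1}$.

  \medskip
  \noindent
  (a) For $i\geqslant0$, the ranks of $(T^+\otimes G^+)_i$ and
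  $(T^-\otimes G^-)_{-i}$ are at most
  $\sum_{a=0}^itr(a+1)^j\leqslant tr(i+1)^{j+1}$. For $i<0$ these modules
  are zero. This gives (S1). As $T$ is minimal, $k\otimes\HH_0(T^+)$ has
  rank $t$ and $\sigma(T^+)\subseteq\m T^-$. The first fact gives (S2),
  because $\HH_0(T^+\otimes G^+)\cong\HH_0(T^+)\otimes\HH_0(G^+)$. The
  second gives (S3).

  \medskip
  \noindent
  (b) The complexes $\Cone\sigma$ and $\Sigma T$ differ only in the signs
  of some differentials, so they are isomorphic. Consequently
  \[
    \Cone(\sigma\otimes X)\cong\Sigma T\otimes X\cong
    \bigoplus_{a\in\mathbb{Z}}\Sigma^a(E\otimes X).
  \]
  In each degree the homology of this complex is
  $\bigoplus_b\HH_b(E\otimes X)$.
\end{proof}

\begin{prp} \label{prp:main}
  Let $F$ be a minimal free complex with $F_0\neq0$ and $F_i=0$ for
  $i<0$, and put $f_i=\rank F_i$. Let $V$ and $W$ be complexes of modules
  of finite length, concentrated in degrees $-s,\ldots,s$, such that
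  \[
    \HH(V)\neq0,\qquad F\otimes V\simeq W,
    \qquad\text{and}\qquad F^*\otimes W\simeq V.
  \]
  Then there is a real number $\delta>0$ such that, for all
  $n\geqslant2s$,
  \[
    (f_0+\cdots+f_{2s})+(f_{n-2s}+\cdots+f_n)\;\geqslant\;
    \delta\,(f_0+\cdots+f_n).
  \]
\end{prp}

\begin{proof}
  Denote the left-hand side by $u_n$, and put $b_n=f_0+\cdots+f_n$.
  Suppose that the conclusion fails, so that
  \[
    \tag{$\dagger$}
    \inf_{n\geqslant2s}\,u_n/b_n=0.
  \]
  We prove the following statement for every $j\geqslant0$.
  \begin{itemize}
  \item[$(*_j)$] There is a sequence $(\theta_\nu)_{\nu\geqslant1}$ of
    splices of order $j$, with ranks $r_\nu$, such that
    \[
      \lim_{\nu\to\infty}d_i(\theta_\nu\otimes Y)/r_\nu=0
      \quad\text{for each $i\in\mathbb{Z}$ and each $Y\in\{V,W\}$.}
    \]
  \end{itemize}
  When $j$ is so large that $\m^jV=0$, this contradicts Lemma
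  \eqref{lem:obstruction}.

  \medskip
  \noindent
  For $(*_0)$, let every $\theta_\nu$ be the identity of $R$. Now assume
  $(*_j)$. We suppress the index $\nu$, and write
  $\theta\colon G^+\to G^-$ for $\theta_\nu$ and $r$ for $r_\nu$. A
  quantity is $o(r)$ if its quotient by $r$ tends to $0$ as
  $\nu\to\infty$, with all other indices held fixed. The letter $Y$
  stands for either of $V$ and $W$.

  \medskip
  \noindent
  \emph{Step 1: Factoring $\theta\otimes Y$ through a bounded complex.}
  The complex $G^+\otimes Y$ is zero in degrees below $-s$, and
  $G^-\otimes Y$ is zero in degrees above $s$. For $i>s$, the long exact
  sequence of the cone therefore gives
  \begin{equation} \label{eq:outside}
    \begin{aligned}
      h_i(G^+\otimes Y)&\leqslant d_{i+1}(\theta\otimes Y)=o(r),\\
      h_{-i}(G^-\otimes Y)&\leqslant d_{-i}(\theta\otimes Y)=o(r).
    \end{aligned}
  \end{equation}
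  Let $X_Y$ be the soft truncation of $G^+\otimes Y$ at degree $s$,
  \[
    X_Y=\big(0\to\Coker\partial_{s+1}\to(G^+\otimes Y)_{s-1}\to\cdots
    \to(G^+\otimes Y)_{-s}\to0\big).
  \]
  Only the modules $G^+_a$ with $0\leqslant a\leqslant2s$ contribute to
  its terms. So (S1) yields
  \begin{equation} \label{eq:length}
    \ell(X_Y)\leqslant cr,
    \quad\text{where}\quad c=(2s+1)^{j+1}(\ell(V)+\ell(W)).
  \end{equation}
  The morphism $\theta\otimes Y$ is zero in degrees above $s$, and hence
  it is zero on the boundaries in degree $s$. It therefore factors as
  \[
    G^+\otimes Y\xrightarrow{\ p_Y\ }X_Y\xrightarrow{\ q_Y\ }G^-\otimes Y,
  \]
  where $p_Y$ is the canonical surjection. The map $\HH_i(p_Y)$ is
  bijective for $i\leqslant s$, and its target is zero for $i>s$. Thus
  $d_{i+1}(p_Y)$ is zero for $i\leqslant s$ and equals
  $h_i(G^+\otimes Y)$ for $i>s$. By \eqref{eq:outside}, every defect of
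  $p_Y$ is $o(r)$. By $(*_j)$ and Lemma \eqref{lem:defect}, so is every
  defect of $q_Y$.

  \medskip
  \noindent
  Let $P$ be a free complex which does not depend on $\nu$. For every $i$
  we have
  \begin{equation} \label{eq:pq}
    \begin{aligned}
      d_i(P\otimes p_Y)&=o(r)&&\text{if $P$ is bounded below,}\\
      d_i(P\otimes q_Y)&=o(r)&&\text{if $P$ is bounded above.}
    \end{aligned}
  \end{equation}
  To see this, apply Lemma \eqref{lem:tensor}(a) to $\Cone p_Y$, which is
  zero in degrees below $-s$, and to $\Cone q_Y$, which is zero in
  degrees above $s+1$. In both cases the sum in that lemma runs over a
  finite set independent of $\nu$.

  \medskip
  \noindent
  \emph{Step 2: Using the relations between $V$ and $W$.}
  By the hypotheses and Lemma \eqref{lem:tensor}(b),
  \[
    F\otimes G^+\otimes V\simeq G^+\otimes W
    \quad\text{and}\quad
    F^*\otimes G^-\otimes W\simeq G^-\otimes V.
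  \]
  The first of these complexes is the source of $F\otimes p_V$, and the
  second is the target of $F^*\otimes q_W$. For $i>s$ we thus obtain from
  \eqref{eq:outside} and \eqref{eq:pq} that
  \begin{equation} \label{eq:middle}
    \begin{aligned}
      h_i(F\otimes X_V)&\leqslant
        h_i(G^+\otimes W)+d_i(F\otimes p_V)=o(r),\\
      h_{-i}(F^*\otimes X_W)&\leqslant
        h_{-i}(G^-\otimes V)+d_{1-i}(F^*\otimes q_W)=o(r).
    \end{aligned}
  \end{equation}

  \medskip
  \noindent
  \emph{Step 3: Truncating $F$.}
  Fix $n\geqslant2s$, independent of $\nu$, and consider the subcomplex
  $L=(0\to F_n\to\cdots\to F_0\to0)$ of $F$. We claim that
  \begin{equation} \label{eq:L}
    \begin{aligned}
      h(L\otimes X_V)&\leqslant cru_n+o(r),\\
      h(L^*\otimes X_W)&\leqslant cru_n+o(r).
    \end{aligned}
  \end{equation}
  For the first inequality, split the degrees $i$ into three ranges.
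  \begin{itemize}
  \item The terms of $L\otimes X_V$ in degrees $i\leqslant s$ involve
    only $F_0,\ldots,F_{2s}$. By \eqref{eq:length}, their total length is
    at most $cr(f_0+\cdots+f_{2s})$.
  \item The terms in degrees $i\geqslant n-s$ involve only
    $F_{n-2s},\ldots,F_n$. Their total length is at most
    $cr(f_{n-2s}+\cdots+f_n)$.
  \item For the finitely many $i$ with $s<i<n-s$ one has
    $\HH_i(L\otimes X_V)\cong\HH_i(F\otimes X_V)$, since
    $(F/L)\otimes X_V$ is zero in degrees $\leqslant n-s$. The length of
    this module is $o(r)$ by \eqref{eq:middle}.
  \end{itemize}
  For the second inequality, consider $L^*\otimes X_W$ in degrees $-i$,
  with $i$ in the same three ranges. The first two estimates are
  unchanged. The surjection $F^*\otimes X_W\to L^*\otimes X_W$ is
  bijective in degrees $\geqslant s-n$, so in the third range
  $\HH_{-i}(L^*\otimes X_W)\cong\HH_{-i}(F^*\otimes X_W)$, and
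  \eqref{eq:middle} applies again. This proves \eqref{eq:L}.

  \medskip
  \noindent
  Put $E=L\otimes L^*$. It is a bounded minimal free complex of total
  rank $t=b_n^2$. Summing the inequality in Lemma \eqref{lem:tensor}(a)
  over all degrees, we get
  \[
    h(E\otimes X_V)\leqslant b_n\,h(L\otimes X_V)
    \quad\text{and}\quad
    h(E\otimes X_W)\leqslant b_n\,h(L^*\otimes X_W).
  \]
  By \eqref{eq:L}, the following holds for both values of $Y$:
  \begin{equation} \label{eq:E}
    h(E\otimes X_Y)\leqslant cr\,b_nu_n+o(r).
  \end{equation}

  \medskip
  \noindent
  \emph{Step 4: Raising the order.}
  Let $\sigma\colon T^+\to T^-$ be the morphism that Lemma
  \eqref{lem:periodic} associates to $E$. It depends on $n$, but not on
  $\nu$. The morphism $\sigma\otimes\theta$ is a splice of order $j+1$
  and rank $tr$, and $\sigma\otimes\theta\otimes Y$ is the composite
  \[
    T^+\otimes G^+\otimes Y\longrightarrow T^+\otimes X_Y
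    \longrightarrow T^-\otimes X_Y\longrightarrow T^-\otimes G^-\otimes Y
  \]
  of $T^+\otimes p_Y$, $\sigma\otimes X_Y$, and $T^-\otimes q_Y$. The
  defects of the two outer maps are $o(r)$ by \eqref{eq:pq}. Those of the
  middle map equal $h(E\otimes X_Y)$ by Lemma \eqref{lem:periodic}(b).
  Now Lemma \eqref{lem:defect} and \eqref{eq:E} give
  \begin{equation} \label{eq:final}
    \limsup_{\nu\to\infty}
    \frac{d_i(\sigma\otimes\theta_\nu\otimes Y)}{t\,r_\nu}
    \leqslant c\,\frac{u_n}{b_n}
    \qquad\text{for every } i\in\mathbb{Z}.
  \end{equation}

  \medskip
  \noindent
  The constant $c$ does not depend on $n$. Given an integer
  $m\geqslant1$, first use $(\dagger)$ to choose $n$ with $cu_n/b_n<1/m$.
  Then use \eqref{eq:final} to choose $\nu$ so large that
  \[
    d_i(\sigma\otimes\theta_\nu\otimes Y)<t\,r_\nu/m
    \quad\text{for } |i|\leqslant m \text{ and } Y\in\{V,W\}.
  \]
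  Let $\theta'_m$ be this splice $\sigma\otimes\theta_\nu$. The sequence
  $(\theta'_m)_{m\geqslant1}$ satisfies $(*_{j+1})$. This completes the
  induction, and with it the proof.
\end{proof}

\section{Growth of Betti numbers and Bass numbers}

\noindent
We now apply Proposition \eqref{prp:main} to the minimal free resolution
of a semidualizing complex $C$. The roles of $V$ and $W$ are played by
$K\in\A_C$ and $C\otimes K\in\B_C$.

\begin{thm} \label{thm:A}
  Let $C$ be a semidualizing $R$--complex which is not isomorphic in
  $\mathsf{D}(R)$ to a shift of $R$. There is a real number
  $\varepsilon>0$ such that
  \[
    \beta_n(C)\geqslant\varepsilon\sum_{i<n}\beta_i(C)
    \qquad\text{for all } n\gg0.
  \]
  In particular, the Betti numbers of $C$ grow exponentially.
\end{thm}

\begin{proof}
  Let $F$ be a minimal free resolution of $C$. After a shift we may
  assume that $F_0\neq0$ and $F_i=0$ for $i<0$. Put $f_n=\beta_n(C)$ and
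  $b_n=f_0+\cdots+f_n$.

  \medskip
  \noindent
  The complex $F$ is unbounded. Indeed, if it were bounded, then
  $\Hom(F,F)\simeq R$ would give
  $\Hom_k(k\otimes F,k\otimes F)\simeq k$. As $k\otimes F$ has zero
  differential, this would force $F\cong R$, which is excluded. Hence
  $b_n\to\infty$.

  \medskip
  \noindent
  The total homology of $K$, and that of $F\otimes K\simeq C\otimes K$,
  is finitely generated and annihilated by $\m$. By Lemma
  \eqref{lem:model} there are complexes $V\simeq K$ and
  $W\simeq F\otimes K$ of modules of finite length, both concentrated in
  degrees $-s,\ldots,s$ for some $s\geqslant0$. Clearly $\HH(V)\neq0$ and
  $F\otimes V\simeq W$. Since $W$ is bounded and $K$ is a bounded free
  complex, we also have
  \begin{align*}
    F^*\otimes W&\cong\Hom(F,W)\simeq\Hom(F,F\otimes K)\\
    &\cong\Hom(F,F)\otimes K\simeq K\simeq V.
  \end{align*}
  Let $\delta>0$ be the number provided by Proposition \eqref{prp:main}.
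  Because $b_n\to\infty$, the inequality in that proposition, taken at
  $n+2s$, yields
  \[
    f_n+\cdots+f_{n+2s}\geqslant\delta b_{n+2s}-b_{2s}
    \geqslant\tfrac12\delta b_{n-1}
    \qquad\text{for } n\gg0.
  \]
  By Lemma \eqref{lem:ratio}, the left-hand side is at most
  $(2s+1)\lambda^{2s}f_n$ for $n\gg0$. So with
  $\varepsilon=\delta/(2(2s+1)\lambda^{2s})$ there is an $N\geqslant0$
  such that $f_n\geqslant\varepsilon b_{n-1}$ for all $n>N$. This is the
  first assertion.

  \medskip
  \noindent
  For $n>N$ it follows that $b_n\geqslant(1+\varepsilon)b_{n-1}$, and
  hence that
  \[
    f_n\geqslant\varepsilon b_{n-1}\geqslant
    \varepsilon(1+\varepsilon)^{n-1-N}.
  \]
  Thus any $\alpha$ with $1<\alpha<1+\varepsilon$ satisfies
  $f_n\geqslant\alpha^n$ for $n\gg0$.
\end{proof}

\begin{thm} \label{thm:B}
  If $R$ is not Gorenstein, then there is a real number $\varepsilon>0$
  such that
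  \[
    \mu^n(R)\geqslant\varepsilon\sum_{i<n}\mu^i(R)
    \qquad\text{for all } n\gg0.
  \]
  In particular, the Bass numbers of $R$ grow exponentially.
\end{thm}

\begin{proof}
  Completion affects neither the Bass numbers nor the Gorenstein
  property, so we may assume that $R$ is complete. Then $R$ has a
  dualizing complex $D$, and after a shift one has $\RHom(k,D)\simeq k$;
  see \cite[chap.\,V, \S10 and prop.\,3.4]{Hartshorne}. The isomorphisms
  \begin{align*}
    \RHom(k,R)&\simeq\RHom(k,\RHom(D,D))\\
    &\simeq\RHom(D,\RHom(k,D))\simeq\RHom(D,k)
  \end{align*}
  show that $\mu^n(R)=\beta_n(D)$ for all $n$. The injective dimension of
  $D$ is finite and that of $R$ is not, so $D$ is not a shift of $R$. Now
  apply Theorem \eqref{thm:A} to $D$.
\end{proof}

\begin{rmk}
  Lemma \eqref{lem:ratio} bounds the sequences in Theorems \eqref{thm:A}
  and \eqref{thm:B} from above by an exponential function, so the order
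  of growth is optimal. The constant $\varepsilon$ is obtained by
  contradiction, and the proof gives no value for it.

  \medskip
  \noindent
  Iterating the inequality in Theorem \eqref{thm:B}, one gets
  \[
    \mu^{n+q}(R)\geqslant\varepsilon(1+\varepsilon)^{q-1}\mu^n(R)
    \qquad\text{for } n\gg0 \text{ and all } q\geqslant1.
  \]
  Hence there is a $q_0$ such that $\mu^{n+q}(R)\geqslant2\mu^n(R)$
  whenever $q\geqslant q_0$ and $n\gg0$. We do not decide whether
  consecutive Bass numbers must eventually increase; see \cite{CSV} for
  results on that problem.
\end{rmk}

\noindent
Finally, we pass from $C$ to the objects of its Auslander categories.

\begin{cor} \label{cor:AB}
  Let $C$ be a semidualizing complex which is not a shift of $R$, and let
  $M$ be a finite complex with $\HH(M)\neq0$.
  \begin{enumerate}
  \item[\upshape(a)] If $M\in\A_C$, then the Bass numbers of $M$ grow
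    exponentially.
  \item[\upshape(b)] If $M\in\B_C$, then the Betti numbers of $M$ grow
    exponentially.
  \end{enumerate}
\end{cor}

\begin{proof}
  Note that $k\Lotimes C\simeq\bigoplus_n\Sigma^nk^{\beta_n(C)}$.

  \medskip
  \noindent
  (a) The complex $N=C\Lotimes M$ is finite, and $M\simeq\RHom(C,N)$.
  Hence $\HH(N)\neq0$, and so $\mu^a(N)\neq0$ for some $a$. From
  \[
    \RHom(k,M)\simeq\RHom(k\Lotimes C,N)
  \]
  we get $\mu^{n+a}(M)\geqslant\beta_n(C)\mu^a(N)\geqslant\beta_n(C)$ for
  all $n$. The claim follows from Theorem \eqref{thm:A}.

  \medskip
  \noindent
  (b) Here $N=\RHom(C,M)$ is finite, and $M\simeq C\Lotimes N$. Choose
  $a$ with $\beta_a(N)\neq0$. The isomorphism
  $k\Lotimes M\simeq(k\Lotimes C)\Lotimes N$ gives
  $\beta_{n+a}(M)\geqslant\beta_n(C)$ for all $n$, and Theorem
  \eqref{thm:A} applies once more.
\end{proof}

\begin{cor} \label{cor:Gdim}
  Assume that $R$ has a dualizing complex and is not Gorenstein, and let
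  $M\neq0$ be a finitely generated $R$--module.
  \begin{enumerate}
  \item[\upshape(a)] If $M$ has finite Gorenstein projective dimension,
    then its Bass numbers grow exponentially.
  \item[\upshape(b)] If $M$ has finite Gorenstein injective dimension,
    then its Betti numbers grow exponentially.
  \end{enumerate}
\end{cor}

\begin{proof}
  Let $D$ be a dualizing complex; it is not a shift of $R$. By
  Christensen--Frankild--Holm \cite[thm.\,4.1 and 4.4]{CFH}, a module has
  finite Gorenstein projective dimension exactly when it lies in $\A_D$,
  and finite Gorenstein injective dimension exactly when it lies in
  $\B_D$. So both statements are instances of Corollary \eqref{cor:AB}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHS}
I.~M. Aberbach, A.~Hosry, and J.~Striuli, \emph{Uniform Artin--Rees
bounds for syzygies}, Adv. Math. \textbf{285} (2015), 478--496.

\bibitem{Avramov}
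L.~L. Avramov, \emph{A cohomological study of local rings of embedding
codepth 3}, J. Pure Appl. Algebra \textbf{216} (2012), 2489--2506.

\bibitem{AF}
L.~L. Avramov and H.-B. Foxby, \emph{Ring homomorphisms and finite
Gorenstein dimension}, Proc. London Math. Soc. (3) \textbf{75} (1997),
241--270.

\bibitem{Bass}
H.~Bass, \emph{On the ubiquity of Gorenstein rings}, Math. Z.
\textbf{82} (1963), 8--28.

\bibitem{CG}
J.~Cheeger and M.~Gromov, \emph{$L_2$-cohomology and group cohomology},
Topology \textbf{25} (1986), 189--215.

\bibitem{Christensen}
L.~W. Christensen, \emph{Semi-dualizing complexes and their Auslander
categories}, Trans. Amer. Math. Soc. \textbf{353} (2001), 1839--1883.

\bibitem{CFH}
L.~W. Christensen, A.~Frankild, and H.~Holm, \emph{On Gorenstein
projective, injective and flat dimensions---a functorial description with
applications}, J. Algebra \textbf{302} (2006), 231--279.

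\bibitem{CSV}
L.~W. Christensen, J.~Striuli, and O.~Veliche, \emph{Growth in the
minimal injective resolution of a local ring}, J. Lond. Math. Soc. (2)
\textbf{81} (2010), 24--44.

\bibitem{EH}
E.~E. Enochs and H.~Holm, \emph{Cotorsion pairs associated with Auslander
categories}, Israel J. Math. \textbf{174} (2009), 253--268.

\bibitem{Foxby}
H.-B. Foxby, \emph{Gorenstein modules and related modules}, Math. Scand.
\textbf{31} (1972), 267--284.

\bibitem{Gerko}
A.~Gerko, \emph{On the structure of the set of semidualizing complexes},
Illinois J. Math. \textbf{48} (2004), 965--976.

\bibitem{Golod}
E.~S. Golod, \emph{$G$-dimension and generalized perfect ideals}, Trudy
Mat. Inst. Steklov. \textbf{165} (1984), 62--66.

\bibitem{Hartshorne}
R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Mathematics,
vol.~20, Springer-Verlag, Berlin, 1966.

\bibitem{JL}
D.~A. Jorgensen and G.~J. Leuschke, \emph{On the growth of the Betti
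sequence of the canonical module}, Math. Z. \textbf{256} (2007),
647--659.

\bibitem{SW}
S.~Sather-Wagstaff, \emph{Bass numbers and semidualizing complexes},
Commutative algebra and its applications, Walter de Gruyter, Berlin,
2009, pp.~349--381.

\end{thebibliography}

\end{document}
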